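\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{Least action and finite time blow--up for supercritical NLS equations on metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time--dependent nonlinear Schr\"odinger equation with focusing $L^2$--supercritical power on any metric graph, compact or not, whose edge lengths are bounded from below. We prove that below the least action the sign of the Nehari functional decides between global existence and blow--up in finite time. No symmetry or localization of the data is assumed, only a bound on the mass which cannot be removed. This yields a Glassey criterion on every such graph, the circle included. We also show that, at large frequencies, least action solutions and the peaked solutions carried by terminal edges are strongly unstable, and that no solution has a gradient diverging in infinite time. The proofs rest on a virial weight which is built from the solution through an obstacle problem.
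\end{abstract}

\section{Introduction}

The nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\partial_t\psi+\psi''+|\psi|^{p-1}\psi=0
\end{equation}
on a metric graph $\G$, with Kirchhoff conditions at the vertices, is a basic model for waves in branched structures (see \cite{BK,KNP}). Most of its theory concerns standing waves $e^{i\lambda t}u(x)$, whose profiles solve
\begin{equation}\label{stat}
-u''+\lambda u=|u|^{p-1}u
\end{equation}
and are the critical points of an action functional.

For large $\lambda$ these profiles are well understood. Dovetta, Ghimenti, Micheletti and Pistoia \cite{DGMP} proved that, on a compact graph with a terminal edge, positive solutions of low action are half--solitons peaked at a vertex of degree 1, and they constructed one at each such vertex. Least action and edge--localized states were studied further in \cite{BMP,KS}, peaks at other vertices in \cite{CDPS}, and general concentrating sequences in \cite{CDGJT}. In the $L^2$--supercritical range $p>5$, solutions of prescribed mass on compact graphs were found in \cite{CJS}.

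Much less is known about what these solutions mean for the flow of \eqref{nls}. On the line the answer is classical when $p>5$ and the data have finite variance. Negative energy forces blow--up in finite time (Glassey \cite{Gl}). More generally, the least action is the level below which a single sign separates global from exploding solutions, and the soliton is unstable by blow--up (Berestycki and Cazenave \cite{BC}). Both facts come from the virial identity for the convex weight $x^2$.

That identity survives on star graphs, where it was used in \cite{GO}. Minimal mass blow--up on star graphs, for $p=5$, is studied in \cite{GLR,BGG}. On a general graph there is no such weight. A compact graph carries no nonconstant convex function, and a weight with nonzero slope at a junction produces vertex terms without a sign. If the weight is truncated, the potential energy in the region of truncation cannot be controlled when $p>5$.

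The difficulty is already present on the circle. The virial criteria known to us there need a symmetry which reduces the problem to a Dirichlet one \cite{Ka}, or they concern $p=5$ and suitably localized data \cite{OT}. In Euclidean space, truncation gives only the alternative between blow--up in finite time and unboundedness in infinite time \cite{HR,DWZ}. Very recently Liu and Yang \cite{LY} removed this alternative in $\R^d$, $d\ge2$, for critical Sobolev index in $(0,1/2]$. Theirs is the closest result to Theorem \ref{thm:main} below. We do not use it, and we claim no priority for the special case $\G=\R$.

Our purpose is to establish the Glassey and Berestycki--Cazenave theorems on arbitrary graphs. We first describe the results informally.

First, the least action of $\G$ is the exact threshold of the dichotomy between global existence and finite time blow--up (Theorem \ref{thm:main}). This holds for all $H^1$ data whose mass is at most a fixed fraction of the mass that the constant solution of \eqref{stat} puts on a shortest edge. In particular, sufficiently negative energy always leads to blow--up (Corollary \ref{cor:glassey}).

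Second, we go slightly above the threshold, where every solution is bounded or explodes in finite time (Theorem \ref{thm:above}). All the low action solutions of \cite{DGMP} turn out to be unstable by blow--up, whichever terminal edge carries their peak (Theorem \ref{thm:inst}).

Third, at any mass and energy, the time averages of the kinetic energy obey a universal bound (Theorem \ref{thm:bound}). Hence the gradient never diverges in infinite time. This is in contrast with the $L^2$--critical equation, for which it can do so both in the plane \cite{MR} and on the two--dimensional torus \cite{Ch}.

The main idea is to let the solution choose the weight. We fold $\G$ onto a short interval, sending all vertices to one endpoint, and we consider a bounded \emph{convex} functional of the folded density, defined by an obstacle problem. Its gradient is a virial weight with second derivative close to $-1$ wherever $|\psi|$ is large, however many peaks there are and however thin they may be. The weight moves with the solution, but by convexity this motion contributes a term of the right sign and never has to be estimated.

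Several classical ideas are used along the way: the potential well of \cite{PS}, the dilation argument of \cite{BC}, the local Lyapunov functional of \cite{SS}, the no--return principle of \cite{NS}, and a bound on the momentum in the spirit of \cite{Ba}. The obstacle problem is the one--dimensional partial balayage (see \cite{GS}), and the Sobolev estimate for its maximal function follows the idea of \cite{Ki}.

Some questions remain open. Our argument needs $p>5$ and says nothing about $p=5$. We do not prove strong instability of the multipeaked solutions of \cite{DGMP}. Finally, far above the least action we bound global solutions only on average in time, and we do not know whether they are always bounded.

\medskip
Section \ref{sec:set} contains the setting and the statements. Section \ref{sec:vir} constructs the weight and proves Theorem \ref{thm:bound}. Section \ref{sec:below} proves Theorem \ref{thm:main}, and Section \ref{sec:low} deals with Theorems \ref{thm:above}--\ref{thm:inst}.

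\section{Setting and main results}\label{sec:set}

Throughout, $p>5$ and $\G$ is a connected metric graph with finitely or countably many edges and vertices of finite degree. Loops and half--lines are allowed. We fix a number $\ell\in(0,\infty)$ such that
\[
\text{every edge of $\G$ has length at least }\ell .
\]
This covers compact graphs, graphs with half--lines, periodic graphs and homogeneous trees.

The space $H^1(\G)$ consists of the continuous complex functions on $\G$ with $u,u'\in L^2(\G)$. We set
\[
M(u)=\int_\G|u|^2,\qquad K(u)=\int_\G|u'|^2,\qquad P(u)=\int_\G|u|^{p+1},\qquad E=\frac K2-\frac P{p+1}.
\]
Every point lies in a segment of length $\ell$, so that
\begin{equation}\label{sup}
\|u\|_\infty^2\le M(u)/\ell+2\sqrt{M(u)K(u)} .
\end{equation}

The Kirchhoff Laplacian $\Delta$ is the self--adjoint operator associated with the form $-K$ on $H^1(\G)$. The nonlinearity is locally Lipschitz both on $H^1(\G)$ and on the domain of $\Delta$, so the standard Cauchy theory applies (see \cite{Ca}). Each $u_0\in H^1(\G)$ generates a unique maximal solution $\psi\in C((T_-,T_+),H^1(\G))$ of \eqref{nls}. It depends continuously on $u_0$, conserves $M$ and $E$, and stays in the domain of $\Delta$ if it starts there. If $T_+<\infty$, then $K(\psi(t))\to\infty$ as $t\uparrow T_+$, and similarly for $T_-$.

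For $\lambda>0$, the action, the Nehari functional and the least action are
\[
I_\lambda=E+\frac\lambda2M,\qquad N_\lambda=K+\lambda M-P,\qquad
d_\lambda=\inf\{I_\lambda(u):u\ne0,\ N_\lambda(u)=0\}>0 .
\]
A minimizer solves \eqref{stat} and is called a least action solution. It exists if $\G$ is compact, but we do not assume that it does.

\begin{thm}\label{thm:main}
There are constants $c_*,C>0$, depending only on $p$, with the following property. Let $\lambda>0$ and let $u_0\in H^1(\G)$ satisfy
\begin{equation}\label{mass}
M(u_0)\le c_*\,\ell\,\lambda^{\frac2{p-1}} .
\end{equation}
\begin{enumerate}
\item If $I_\lambda(u_0)<d_\lambda$ and $N_\lambda(u_0)\ge0$, then $\psi$ is global and bounded in $H^1(\G)$.
\item If $I_\lambda(u_0)<d_\lambda$ and $N_\lambda(u_0)<0$, then $\psi$ blows up in finite time in both directions, and
\[
T_+-T_-\le C\lambda^{-\frac2{p-1}}\,\frac{M(u_0)^{3/2}}{(d_\lambda-I_\lambda(u_0))^{1/2}} .
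\]
\item If $I_\lambda(u_0)=d_\lambda$ and $N_\lambda(u_0)<0$, then $\psi$ blows up in finite time in at least one direction.
\end{enumerate}
\end{thm}

Any given mass satisfies \eqref{mass} when $\lambda$ is large. On a star graph made of half--lines $\ell$ is arbitrary, and \eqref{mass} is no restriction.

\begin{cor}\label{cor:glassey}
There is $C_*>0$, depending only on $p$, such that every $u_0\ne0$ with
\[
E(u_0)\le-C_*\,\ell^{-\frac{p-1}2}M(u_0)^{\frac{p+1}2}
\]
generates a solution which blows up in finite time in both directions.
\end{cor}

\begin{rem}
These statements are sharp in two respects. On a compact graph of total length $|\G|$, constant data give global solutions, with
\[
E=-\tfrac1{p+1}|\G|^{-\frac{p-1}2}M^{\frac{p+1}2}.
\]
Large constants have $I_\lambda<0$ and $N_\lambda<0$. So \eqref{mass} cannot be dropped, and on the circle both \eqref{mass} and Corollary \ref{cor:glassey} are optimal up to the constants.

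Moreover, on a compact graph with $\lambda\ell^2$ large, $d_\lambda$ cannot be replaced by a larger number in Claim 2. Indeed, a least action solution at a frequency $\lambda'$ slightly above $\lambda$ is a global datum satisfying \eqref{mass} and $N_\lambda<0$, and its action $I_\lambda$ is at most $d_{\lambda'}\le(\lambda'/\lambda)^{\frac{p+1}{p-1}}d_\lambda$.
\end{rem}

For large $\lambda$ the least action is of order $\lambda^{\frac{p+3}{2(p-1)}}$. The next result therefore reaches a fixed proportion above it.

\begin{thm}\label{thm:above}
There is $\eta_*>0$, depending only on $p$, such that the following holds. If $\lambda\ell^2\ge1$, if $u_0$ satisfies \eqref{mass} and if
\[
I_\lambda(u_0)\le d_\lambda+\eta_*\lambda^{\frac{p+3}{2(p-1)}},
\]
then either $T_+<\infty$ or $\sup_{t\ge0}\|\psi(t)\|_{H^1}<\infty$.
\end{thm}

We call a solution $u$ of \eqref{stat} \emph{strongly unstable} if, for every sufficiently small $\varepsilon>0$, the datum $(1+\varepsilon)u$ leads to blow--up in finite time in both directions. Let
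\[
U(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\cosh^{-\frac2{p-1}}\Big(\frac{p-1}2x\Big)
\]
be the soliton, and let $m_\infty=\frac{p-1}{2(p+1)}\|U\|_{H^1(\R^+)}^2$ be its action on the half--line.

\begin{thm}\label{thm:inst}
\begin{enumerate}
\item If $\lambda\ell^2$ exceeds a constant depending only on $p$, every least action solution is strongly unstable.
\item Let $\G$ be compact with at least one terminal edge. Let $\lambda_n\to\infty$, and let $u_n$ be positive solutions of \eqref{stat} with $\lambda=\lambda_n$ and $\lambda_n^{-\frac{p+3}{2(p-1)}}I_{\lambda_n}(u_n)\to m_\infty$. Then $u_n$ is strongly unstable for all large $n$.
\end{enumerate}
\end{thm}

Claim 2 applies to the one--peaked solutions of \cite[Theorem 2]{DGMP}, at every terminal vertex. Our last result makes no assumption on the datum.

\begin{thm}\label{thm:bound}
Let $\psi$ be a solution with mass $M$ and energy $E$. Whenever $(t_0-\tau,t_0+\tau)\subset(T_-,T_+)$,
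\[
\frac1\tau\int_{t_0-\tau/2}^{t_0+\tau/2}K(\psi(t))\,dt\le
C\Big[|E|+\frac M{\ell^2}+M\Big(\frac M\ell\Big)^{\frac{p-1}2}+M\Big(\frac M\tau\Big)^{\frac{2(p-1)}{p+3}}\Big],
\]
where $C$ depends only on $p$. In particular, $K(\psi(t))\to\infty$ as $t\uparrow T_+$ if and only if $T_+<\infty$. In that case
\[
\liminf_{t\uparrow T_+}\,(T_+-t)^{\frac{p-1}{p+3}}\|\psi'(t)\|_2<\infty .
\]
\end{thm}

An integrated upper bound on the blow--up rate for radial solutions in $\R^d$, $d\ge2$, was obtained in \cite{MRS}.

\subsection{Notations}
\begin{itemize}
\item We put $\sigma=\frac{p-1}2$, so that $\sigma>2$.
\item The letters $c,C$ denote positive constants depending at most on $p$. They do not depend on the parameter $\delta$ below until $\delta$ has been fixed in terms of $p$.
\item The map $\psi\mapsto\lambda^{-\frac1{p-1}}\psi(t/\lambda,x/\sqrt\lambda)$ reduces the frequency to $1$. It multiplies lengths by $\sqrt\lambda$, the mass by $\lambda^{\frac12-\frac1\sigma}$ and the action by $\lambda^{-\frac12-\frac1\sigma}$. In Sections \ref{sec:below}--\ref{sec:low} we thus take $\lambda=1$ and write $I,N,d$. Condition \eqref{mass} becomes $M\le c_*\ell$.
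\end{itemize}

\section{A virial weight adapted to the solution}\label{sec:vir}

Fix an orientation of each edge. We call a real function $a$ on the edges an \emph{admissible field} if:
\begin{itemize}
\item $a$ is $H^2_{\rm loc}$ on each closed edge and vanishes at every vertex;
\item $a$ and $a'$ are bounded, and $a'$ is continuous on $\G$;
\item the map $u\mapsto a''u$ is bounded from $H^1(\G)$ to $L^2(\G)$.
\end{itemize}
For such a field we set
\[
B_a(u)=\im\int_\G a\,\bar uu',\qquad
Q_a(u)=\int_\G a'\Big(|u'|^2-\frac\sigma{p+1}|u|^{p+1}\Big)+\frac12\re\int_\G a''\bar uu' .
\]
Every solution of \eqref{nls} satisfies the virial identity
\begin{equation}\label{virial}
\frac d{dt}B_a(\psi)=2Q_a(\psi).
\end{equation}
Indeed, for data in the domain of $\Delta$ the left--hand side equals
\[
-\re\int_\G(\psi''+|\psi|^{p-1}\psi)(2a\bar\psi'+a'\bar\psi),
\]
and we integrate by parts. No vertex term appears, because $a$ vanishes at the vertices and $a'\psi\in H^1(\G)$. The general case follows by continuous dependence.

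\subsection{A convex functional of the density}

Let $\delta\in(0,1)$ and $M,h,s_0>0$, with $s_0\ge2M/h$, and put $s_1=s_0e^{1/\delta}$. Let $\mathcal D$ be the set of functions $\varrho=v^2$, where $v\in H^1_{\rm loc}(\R)$ is nonnegative, even and $2h$--periodic, and $\int_0^h\varrho=M$.

\begin{lem}\label{lem:line}
There is a functional $F:\mathcal D\to[0,M^3/s_0^2]$, continuous for the norm of $L^1(0,h)$, with the following property. For every $\varrho=v^2\in\mathcal D$ there is an even $2h$--periodic function $\Psi\in H^3_{\rm loc}(\R)$ such that, with $q=-\Psi''$,
\begin{enumerate}
\item $F(\tilde\varrho)\ge F(\varrho)+\int_0^h\Psi(\tilde\varrho-\varrho)$ for every $\tilde\varrho\in\mathcal D$;
\item $|\Psi'|\le M/s_0$ and $-C\delta\le q\le1$, and $q=1$ wherever $\varrho\ge s_1$;
\item $\|q'v\|_{L^2(0,h)}\le C\delta\|v'\|_{L^2(0,h)}$.
\end{enumerate}
\end{lem}

\begin{proof}
We proceed in four steps.

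\step{Step 1: the obstacle problem.}
For $s>M/h$, choose $g_s$ with $g_s''=\varrho-s$. Since $\varrho$ has mean $M/h$, the function $g_s$ tends to $-\infty$ quadratically at both ends. Let $\hat g_s$ be its least concave majorant and set $w_s=\hat g_s-g_s\ge0$. The majorant is the supremum of the chords, so
\begin{equation}\label{chord}
w_s(y)=\sup_{\alpha<y<\beta}\int_\alpha^\beta G_{\alpha,\beta}(y,\xi)\,(\varrho(\xi)-s)\,d\xi ,
\end{equation}
where $G_{\alpha,\beta}$ is the Dirichlet Green function of $-d^2/dy^2$ on $(\alpha,\beta)$. Thus $w_s$ is even and $2h$--periodic, and it is convex in $s$.

Let $\Omega_s=\{w_s>0\}$. Its complement contains the maximum points of $g_s$, so the components of $\Omega_s$ have length at most $2h$. On each component $\hat g_s$ is affine. At a point outside $\Omega_s$, the concave function $\hat g_s$ is touched from below by the $C^2$ function $g_s$. Hence it is differentiable there, and $w_s'=0$. It follows that $w_s'$ is Lipschitz and
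\begin{equation}\label{obst}
w_s''=(s-\varrho)\mathbf 1_{\Omega_s}\quad\text{a.e.}
\end{equation}
Integrating over a component $(\alpha,\beta)$ gives
\begin{equation}\label{length}
s(\beta-\alpha)=\int_\alpha^\beta\varrho\le2M .
\end{equation}

Finally, $y\notin\Omega_s$ if and only if $g_s$ lies below its tangent line at $y$. By Taylor's formula this means that $\Omega_s=\{\varrho^*>s\}$, where
\[
\varrho^*(y)=\sup_{r\ne0}A_r(y),\qquad A_r(y)=2\int_0^1(1-\xi)\varrho(y+\xi r)\,d\xi .
\]
Letting $r\to0$ we see that $\varrho\le\varrho^*$.

\step{Step 2: the functional and its gradient.}
Let $\theta_s(y)=\frac12(y-\alpha)(\beta-y)$ on each component $(\alpha,\beta)$ of $\Omega_s$, and $\theta_s=0$ elsewhere. By \eqref{length},
\[
0\le\theta_s\le M^2/s^2,\qquad|\theta_s'|\le M/s .
\]
For $y\in\Omega_s$, the supremum in \eqref{chord} is attained at the component containing $y$, and $\int_\alpha^\beta G_{\alpha,\beta}(y,\xi)\,d\xi=\theta_s(y)$. We use this component as a competitor for other levels and for other densities, together with the fact that the supremum is always nonnegative.

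Changing the level shows that $-\theta_s(y)$ is a subgradient of $s\mapsto w_s(y)$. Hence $\theta_s(y)=-\partial_sw_s(y)$ for a.e.\ $s$. Changing the density to $\tilde\varrho\in\mathcal D$ and integrating over a period gives
\begin{equation}\label{subgr}
\int_0^h\tilde w_s\ge\int_0^h\theta_s(\tilde\varrho-s),\qquad\text{with equality if }\tilde\varrho=\varrho .
\end{equation}

Fix a smooth nondecreasing function $H_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $H(s)=H_0(\delta\log(s/s_0))$. Then $H'$ is supported in $[s_0,s_1]$ and
\begin{equation}\label{H}
sH'(s)+s^2|H''(s)|\le C\delta .
\end{equation}
Define
\[
F(\varrho)=\int_{s_0}^{s_1}H'(s)\int_0^hw_s\,dy\,ds,\qquad \Psi=\int_{s_0}^{s_1}H'(s)\theta_s\,ds .
\]
Claim 1 and the bound $0\le F\le M^3/s_0^2$ follow from \eqref{subgr}. Moreover $0\le\Psi\le M^2/s_0^2$ and $|\Psi'|\le M/s_0$. Applying Claim 1 in both directions shows that $F$ is Lipschitz in $L^1(0,h)$.

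\step{Step 3: the second derivative of $\Psi$.}
An integration by parts in $s$ gives $\Psi=\int H''(s)w_s\,ds$. By \eqref{obst},
\begin{equation}\label{q}
q=-\int_0^{\varrho^*}H''(s)(s-\varrho)\,ds=H(\varrho^*)-H'(\varrho^*)(\varrho^*-\varrho).
\end{equation}
Since $0\le\varrho\le\varrho^*$, this formula and \eqref{H} complete the proof of Claim 2.

\step{Step 4: the third derivative of $\Psi$.}
Let $\mathcal Mv'$ be the uncentered Hardy--Littlewood maximal function of $v'$. For $r\neq0$,
\[
A_r'(y)=\frac2r\int_0^1\big(\varrho(y+\xi r)-\varrho(y)\big)\,d\xi .
\]
For $\xi\in[0,1]$ we have $|v(y+\xi r)-v(y)|\le|r|\,\mathcal Mv'(y)$. Furthermore
\[
\int_0^1\varrho(y+\xi r)\,d\xi\le2A_{2r}(y)\le2\varrho^*(y).
\]
Writing $\varrho(y+\xi r)-\varrho(y)$ as a difference of squares, we get $|A_r'|\le5\sqrt{\varrho^*}\,\mathcal Mv'$. This bound does not depend on $r$. Hence $\varrho^*\in H^1_{\rm loc}$ and $|(\varrho^*)'|\le5\sqrt{\varrho^*}\,\mathcal Mv'$.

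We can now differentiate \eqref{q}:
\[
q'=H'(\varrho^*)\varrho'-H''(\varrho^*)(\varrho^*-\varrho)(\varrho^*)' .
\]
By \eqref{H} and $v^2\le\varrho^*$ we obtain $|q'|v\le C\delta(|v'|+\mathcal Mv')$. The maximal operator is bounded on periodic $L^2$ functions, with a constant independent of the period. This proves Claim 3.
\end{proof}

\subsection{Folding the graph}

\begin{prop}\label{prop:key}
Let $\delta>0$ be smaller than an absolute constant. Let $M>0$, $s_0\ge2M/(\delta\ell)$ and $s_1=s_0e^{1/\delta}$. To every $u\in H^1(\G)$ of mass $M$ one can associate an admissible field $a=a[u]$ such that
\begin{gather}
-C\delta\le a'\le1+C\delta,\qquad |a'-1|\le C\delta\ \text{ where }|u|^2\ge2s_1,\label{a1}\\
|a|\le2M/s_0,\qquad\|a''u\|_2^2\le C\delta^2\big(K(u)+M/\ell^2\big),\label{a2}
\end{gather}
and such that the following holds. Let $\psi$ be a solution of mass $M$, and write $B(t)$ and $Q(t)$ for $B_a(\psi(t))$ and $Q_a(\psi(t))$ with $a=a[\psi(t)]$. If $\Gamma$ is continuous on $[t_1,t_2]\subset(T_-,T_+)$ and $\Gamma(t)\le-Q(t)$ there, then
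\begin{gather}
\int_{t_1}^{t_2}\min\{t-t_1,t_2-t\}\,\Gamma(t)\,dt\le\frac{M^3}{2s_0^2},\label{tent}\\
2\int_{t_1}^{t_2}\Gamma(t)\,dt\le B(t_1)-B(t_2).\label{impulse}
\end{gather}
\end{prop}

\begin{proof}
Put $h=\delta\ell$.

\step{Step 1: the folded density.}
Fix a smooth function $\zeta$, equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,\infty)$. On a bounded edge $[0,l_e]$, choose an integer $n_e$ with $|2hn_e-l_e|\le h$ and set
\[
f(x)=x+(2hn_e-l_e)\,\zeta(x/\ell).
\]
On a half--line set $f(x)=x$. Then $f\in2h\mathbb Z$ at every vertex, $f'=1$ near every vertex, and
\begin{equation}\label{f}
|f'-1|+\ell|f''|+\ell^2|f'''|\le C\delta .
\end{equation}
Each edge is a union of segments which $f$ maps onto intervals $[jh,(j+1)h]$. For $y\in(0,h)$ let
\[
\varrho(y)=\sum_{x\,:\,f(x)\in\pm y+2h\mathbb Z}\frac{|u(x)|^2}{f'(x)},
\]
where each segment contributes one term. Extend $\varrho$ to an even $2h$--periodic function. For every even $2h$--periodic $\Theta\ge0$,
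\begin{equation}\label{push}
\int_0^h\Theta\varrho\,dy=\int_\G\Theta(f)\,|u|^2\,dx .
\end{equation}
On $(0,h)$, the function $v=\sqrt\varrho$ is the Euclidean norm of a square--summable family of $H^1$ functions, one for each segment. By \eqref{f},
\[
\int_0^h(v')^2\le C\big(K(u)+M/\ell^2\big).
\]
Hence $\varrho\in\mathcal D$. Also $|u|^2\le2\varrho(f)$ on $\G$, and $u\mapsto\varrho$ is continuous from $L^2(\G)$ to $L^1(0,h)$.

\step{Step 2: the field.}
Let $\Psi$ and $q$ be given by Lemma \ref{lem:line}. The function $\Psi(f)$ is continuous on $\G$, and we set $a=-\Psi'(f)f'$. Since $\Psi$ is even and periodic, $a$ vanishes at the vertices. Moreover
\[
a'=q(f)f'^2-\Psi'(f)f'',\qquad a''=q'(f)f'^3+3q(f)f'f''-\Psi'(f)f''' .
\]
At every vertex $a'$ takes the value $q(0)$ along all edges, so it is continuous on $\G$. The $L^2$ norms of $a''$ on the segments are uniformly bounded, so $a$ is admissible.

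Since $|\Psi'|\le M/s_0\le h$, \eqref{f} gives
\[
|a'-q(f)|\le C\delta,\qquad|a''|\le2|q'(f)|+C\delta/\ell .
\]
Now \eqref{a1} and \eqref{a2} follow from Claims 2 and 3 of Lemma \ref{lem:line} and from \eqref{push} with $\Theta=(q')^2$.

\step{Step 3: convexity in time.}
Let $\mathcal F(t)$ be the value of $F$ at the folded density of $\psi(t)$. It is a continuous function with values in $[0,M^3/s_0^2]$. Fix $t_0$, freeze the weight $\Psi$ associated with $\psi(t_0)$, and put
\[
V(t)=\int_\G\Psi(f)|\psi(t)|^2 .
\]
Then $V'=-2B_a(\psi)$ with $a=a[\psi(t_0)]$. By \eqref{virial}, $V$ is of class $C^2$, with $V'(t_0)=-2B(t_0)$ and $V''(t_0)=-4Q(t_0)$. By Claim 1 of Lemma \ref{lem:line},
\begin{equation}\label{support}
\mathcal F(t)-\mathcal F(t_0)\ge V(t)-V(t_0)\qquad\text{for all }t .
\end{equation}

Let $\gamma''=4\Gamma$. By \eqref{support}, the continuous function $\mathcal F-\gamma$ has nonnegative lower symmetric second derivative at every point of $(t_1,t_2)$. It is therefore convex. The inequality of convexity at the midpoint gives
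\[
4\int_{t_1}^{t_2}\min\{t-t_1,t_2-t\}\,\Gamma\,dt\le\mathcal F(t_1)+\mathcal F(t_2)-2\mathcal F\Big(\frac{t_1+t_2}2\Big),
\]
and \eqref{tent} follows. Convexity also gives $4\int_{t_1}^{t_2}\Gamma\le\mathcal F'_-(t_2)-\mathcal F'_+(t_1)$. By \eqref{support} at the two endpoints, $\mathcal F'_+(t_1)\ge-2B(t_1)$ and $\mathcal F'_-(t_2)\le-2B(t_2)$. This proves \eqref{impulse}.
\end{proof}

The set $\{|u|^2<2s_1\}$ contributes at most $(2s_1)^\sigma M$ to $P(u)$. Therefore \eqref{a1}--\eqref{a2} imply that, for $a=a[u]$,
\begin{equation}\label{Qa}
Q_a(u)\le K-\frac\sigma{p+1}P+C\delta\Big(K+P+\frac M{\ell^2}\Big)+Cs_1^\sigma M .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
We may assume $M>0$. We have
\[
K-\frac\sigma{p+1}P=\sigma E-\frac{\sigma-2}2K,\qquad P\le C(K+|E|).
\]
Since $\sigma>2$, we can fix $\delta=\delta(p)$ so small that \eqref{Qa} yields
\[
-Q(t)\ge\frac{\sigma-2}4K(\psi(t))-C\Big(|E|+\frac M{\ell^2}+s_0^\sigma M\Big)=:\Gamma(t).
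\]
We apply \eqref{tent} on intervals exhausting $(t_0-\tau,t_0+\tau)$ and obtain
\[
\frac1\tau\int_{t_0-\tau/2}^{t_0+\tau/2}K(\psi(t))\,dt\le C\Big(\frac{M^3}{s_0^2\tau^2}+|E|+\frac M{\ell^2}+s_0^\sigma M\Big).
\]
The choice $s_0=2M/(\delta\ell)+(M/\tau)^{2/(\sigma+2)}$ gives the stated inequality. The two consequences follow by taking $\tau=1$ if $T_+=\infty$, and $\tau=T_+-t_0$ with $t_0\uparrow T_+$ otherwise.
\end{proof}

\section{Blow--up below the least action}\label{sec:below}

From now on $\lambda=1$. Given a small $\delta$, to be fixed in the next lemma, we apply Proposition \ref{prop:key} with
\[
s_1=\delta^{1/\sigma},\qquad s_0=s_1e^{-1/\delta},\qquad c_*=\delta s_0/2 .
\]
This is allowed for every mass $M\le c_*\ell$. Note that $c_*\to0$ as $\delta\to0$.

We record two elementary facts. First,
\begin{equation}\label{IN}
(p+1)I-N=\sigma(K+M).
\end{equation}
Second, testing with a bump supported in a segment of length $\min\{\ell,1\}$ gives
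\begin{equation}\label{d}
d\le C\big(1+\ell^{-1-2/\sigma}\big).
\end{equation}

Inequality \eqref{Qa} contains errors of size $\delta$, whereas $d-I(u)$ may be arbitrarily small. The next lemma overcomes this by deforming $u$ along the field $a[u]$ itself. The errors then affect only a second derivative.

\begin{lem}\label{lem:var}
One can fix $\delta=\delta(p)$ so that the following holds. If $M(u)\le c_*\ell$, $N(u)<0$ and $I(u)\le d+1$, then, with $a=a[u]$,
\begin{equation}\label{var}
-Q_a(u)\ge c\,|N(u)|+c\,(d-I(u))_+-C\,\frac{(I(u)-d)_+}{|N(u)|}.
\end{equation}
\end{lem}

\begin{proof}
We write $K,M,P$ for the values at $u$.

\step{Step 1: preliminary bounds.}
Since $K+M<P\le\|u\|_\infty^{2\sigma}M$, we have $\|u\|_\infty>1$. If $c_*\le1/4$, then \eqref{sup} gives $\sqrt{MK}\ge3/8\ge M/\ell$. Hence $\|u\|_\infty^2\le3\sqrt{MK}$, and using $K<P$ we get
\begin{equation}\label{low}
M/\ell^2\le K,\qquad K^{\sigma-2}M^{\sigma+2}\ge c .
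\end{equation}
Put $\kappa=\frac{\sigma-2}{p+1}>0$, so that $K-\frac\sigma{p+1}P=2I(u)-M-\kappa P$. By \eqref{low} and $s_1^\sigma=\delta$, the error terms in \eqref{Qa} are at most $C\delta P$. For small $\delta$ we obtain
\[
Q_a(u)\le2I(u)-\frac\kappa2P .
\]

Suppose that $P\ge8(d+1)/\kappa$. Then $-Q_a(u)\ge\kappa P/4$. Since $|N(u)|\le P$ and $d-I(u)\le d+P\le CP$, inequality \eqref{var} holds.

Suppose from now on that $P<8(d+1)/\kappa$. If $\ell\le1$, then \eqref{d} and \eqref{low} give
\[
c\le\ell^{-(\sigma+2)(\sigma-2)/\sigma}(c_*\ell)^{\sigma+2}\le c_*^{\sigma+2},
\]
which is false for small $\delta$. Thus $\ell>1$ and $d\le C$. Using \eqref{low} again, we find $C_0$, depending only on $p$, such that
\begin{equation}\label{box}
K,\ M,\ P\in[C_0^{-1},C_0].
\end{equation}

\step{Step 2: the deformation.}
Fix $z_0\in(0,1)$ with $z_0^{\sigma/2}C_0\le(2C_0)^{-1}$. For $z\in[z_0,1]$ put $\tau=z^{-1/2}-1$. If $\delta$ is small, then $1+\tau a'\ge1/2$ by \eqref{a1}. Hence $x\mapsto x+\tau a(x)$ is an increasing $C^1$ diffeomorphism of each edge onto itself. Define $u_z$ by
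\[
u_z(x+\tau a(x))=\frac{u(x)}{\sqrt{1+\tau a'(x)}} .
\]
Since $a'$ is continuous on $\G$, so is $u_z$. A change of variables gives $M(u_z)=M$ and
\[
K(u_z)=\int_\G\frac1{(1+\tau a')^2}\Big|u'-\frac{\tau a''u}{2(1+\tau a')}\Big|^2,\qquad
P(u_z)=\int_\G\frac{|u|^{p+1}}{(1+\tau a')^\sigma}.
\]
In particular $u_z\in H^1(\G)$, these quantities are smooth in $z$, and
\begin{equation}\label{first}
\frac d{dz}I(u_z)\Big|_{z=1}=\frac12Q_a(u).
\end{equation}

\step{Step 3: concavity.}
Let $b=\min\{1,\max\{0,a'\}\}$, so that $|a'-b|\le C\delta$. By \eqref{a2}, \eqref{low} and \eqref{box}, we have $\|a''u\|_2\le C\delta$. Outside the set where $|a'-1|\le C\delta$, the integral of $|u|^{p+1}$ is at most $(2s_1)^\sigma M\le C\delta$. Therefore
\[
K(u_z)=\int_\G\frac{z\,|u'|^2}{\big(b+(1-b)\sqrt z\big)^2}+O(\delta),\qquad P(u_z)=z^{\sigma/2}P+O(\delta),
\]
where the remainders are measured in $C^2([z_0,1])$.

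The derivative in $z$ of $z(b+(1-b)\sqrt z)^{-2}$ is $b(b+(1-b)\sqrt z)^{-3}$, which is nonincreasing. So the integral above is concave in $z$. The function $z^{\sigma/2}$ is uniformly convex on $[z_0,1]$, because $\sigma>2$. We can now fix $\delta$ so small that
\[
\frac{d^2}{dz^2}I(u_z)\le-2c\ \text{ on }[z_0,1],\qquad N(u_{z_0})\ge M-z_0^{\sigma/2}P-C\delta>0 .
\]

\step{Step 4: conclusion.}
Since $N(u_1)=N(u)<0$, there is $z\in(z_0,1)$ with $N(u_z)=0$. The derivative of $N(u_z)$ in $z$ is bounded, so $|N(u)|\le C(1-z)$. By the definition of $d$, by \eqref{first} and by Step 3,
\[
d\le I(u_z)\le I(u)-\tfrac12(1-z)Q_a(u)-c(1-z)^2 .
\]
Hence
\[
-Q_a(u)\ge2\,\frac{d-I(u)}{1-z}+2c(1-z).
\]
As $|N(u)|/C\le1-z\le1$, this implies \eqref{var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_0\ne0$. If $I(u_0)<d$, then $N(\psi(t))$ never vanishes, by conservation of $M$ and $I$, and so it keeps its sign. When it is positive, \eqref{IN} bounds the $H^1$ norm. This proves Claim 1.

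When it is negative, Lemma \ref{lem:var} allows the constant function $\Gamma=c(d-I(u_0))$ in \eqref{tent}. Thus
\[
(t_2-t_1)^2\,(d-I(u_0))\le CM(u_0)^3\qquad\text{whenever }T_-<t_1<t_2<T_+ .
\]
Undoing the scaling gives Claim 2.

Finally, let $I(u_0)=d$ and $N(u_0)<0$. If $N(\psi(t))$ vanished at some time, $\psi(t)$ would be a least action solution. Then $\psi$ would be a standing wave, contradicting $N(u_0)<0$. So $N(\psi(t))<0$ throughout, and we may take $\Gamma=c|N(\psi(t))|>0$. If $\psi$ were global, the left--hand side of \eqref{tent} on $[-T,T]$ would diverge as $T\to\infty$. This proves Claim 3.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:glassey}]
Take $C_*=c_*^{-\sigma}$ and $\lambda=|E(u_0)|/M(u_0)$. Then \eqref{mass} holds. Moreover $I_\lambda(u_0)=E(u_0)/2<0$ and $N_\lambda(u_0)\le2I_\lambda(u_0)<0$, so Claim 2 of Theorem \ref{thm:main} applies.
\end{proof}

\section{Dynamics near low action solutions}\label{sec:low}

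In this section $\lambda=1$ and $\ell\ge1$. By \eqref{sup}, every $u\ne0$ with $N(u)\le0$ has $K+M\ge c$. Together with \eqref{d}, this gives $c\le d\le C$.

\subsection{Solutions do not return to the Nehari manifold}

\begin{lem}\label{lem:pass}
There are $c_1,C_1,\varepsilon_1>0$, depending only on $p$, with $C_1\sqrt{\varepsilon_1}<1$ and such that the following holds. Let $0<\varepsilon\le\varepsilon_1$, $M(u_0)\le c_*\ell$ and $I(u_0)\le d+c_1\varepsilon^2$, and put $\nu(t)=-N(\psi(t))$. Then every component of $\{t:\nu(t)>\varepsilon\}$ is bounded. If both of its endpoints lie in $(T_-,T_+)$, then $\nu\le C_1\sqrt\varepsilon$ on it.
\end{lem}

\begin{proof}
For small $c_1$, Lemma \ref{lem:var} gives $-Q(t)\ge c\nu(t)$ whenever $\nu(t)\ge\varepsilon$. By \eqref{tent}, the components are bounded.

Consider the times at which $0\le\nu\le1$. There $K+M$ and $P$ lie between two positive constants, by \eqref{IN}. Since $N=2I-\frac{p-1}{p+1}P$ and $I$ is conserved, the equation gives at those times
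\begin{equation}\label{speed}
|\nu'|\le C\int_\G|\psi|^{p-1}|\psi'|^2\le C .
\end{equation}

Next, let $u=\psi(t)$ at a time when $\nu(t)=\varepsilon$. For every $w\ne0$ we have
\[
S(w):=\max_{\theta>0}I(\theta w)=\frac{p-1}{2(p+1)}\big(K(w)+M(w)\big)^{\frac{p+1}{p-1}}P(w)^{-\frac2{p-1}}\ge d .
\]
For $w=u$ the maximum is attained at some $\theta\in[1-C\varepsilon,1]$, and $|\partial_\theta I(\theta u)|\le C\varepsilon$ between that point and $1$. Hence $S(u)\le d+C\varepsilon^2$. Comparing this with $S(|u|)\ge d$ we get
\[
\int_{\{u\ne0\}}\frac{(\im\bar uu')^2}{|u|^2}=K(u)-K(|u|)\le C\varepsilon^2 .
\]
By the Cauchy--Schwarz inequality and \eqref{a2}, it follows that $|B(t)|\le C\varepsilon$.

Now let $(t_1,t_2)$ be a component with both endpoints in $(T_-,T_+)$. By \eqref{impulse}, $\int_{t_1}^{t_2}\nu\,dt\le C\varepsilon$. On the other hand, if $\nu$ reaches a value $\nu_1\in[2\varepsilon,1]$, then \eqref{speed} shows that this integral is at least $c\nu_1^2$. The conclusion follows for $C_1$ large and $\varepsilon_1$ small.
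\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:above}]
Take $\varepsilon=\varepsilon_1$ and $\eta_*=c_1\varepsilon_1^2$, and suppose that $T_+=\infty$. By Lemma \ref{lem:pass}, there is $t_1\ge0$ with $\nu(t_1)\le\varepsilon$, and $\nu\le1$ at all later times. By \eqref{IN}, $\psi$ is bounded in $H^1(\G)$ for $t\geq0$.
\end{proof}

\subsection{Strong instability}

Let $\G$ and $u_n$ be as in Claim 2 of Theorem \ref{thm:inst}. Denote by $\G_n$ the graph dilated by $\sqrt{\lambda_n}$, by $d_n$ its least action at frequency $1$, and by $\varphi_n$ the rescaled solution.

We use two results of \cite{DGMP}. By \cite[Corollary 4]{DGMP}, $d_n\to m_\infty$. (Complex competitors do not lower the infimum, since $K(|u|)\le K(u)$.) By \cite[Theorem 1]{DGMP}, along a subsequence there is a terminal edge $e_n=[0,l_n]$, with $0$ the vertex of degree 1, on which $\varphi_n\to U$ in $C^2_{\rm loc}$.

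Since $I(\varphi_n)\to m_\infty$, we also have $\|\varphi_n\|_{H^1(\G_n)}\to\|U\|_{H^1(\R^+)}$. Therefore
\begin{equation}\label{conv}
\|\varphi_n-U\|_{H^1(e_n)}+\|\varphi_n\|_{H^1(\G_n\setminus e_n)}\to0,\qquad I(\varphi_n)-d_n\to0 .
\end{equation}
It suffices to argue along such a subsequence.

Let $\chi$ be a smooth function equal to $1$ on $[0,1/3]$ and to $0$ on $[2/3,\infty)$. Let $a_n(x)=x\chi(x/l_n)$ on $e_n$, and $a_n=0$ elsewhere. This field is admissible, and $Q_{a_n}(\varphi_n)=0$ by \eqref{virial}. Put
\[
r_n(u)=\min_{\theta\in\R}\|u-e^{i\theta}\varphi_n\|_{H^1(\G_n)} .
\]

\begin{lem}\label{lem:cone}
There are $r_0,c_2>0$ such that, for large $n$, the conditions $0<r_n(u)\le r_0$, $I(u)\le I(\varphi_n)$ and $N(u)\le0$ imply
\[
N(u)\le-c_2r_n(u),\qquad Q_{a_n}(u)\le-c_2r_n(u).
\]
\end{lem}

\begin{proof}
On $\R^+$, with the Neumann condition, consider
\[
L_+=-\partial_x^2+1-pU^{p-1},\qquad L_-=-\partial_x^2+1-U^{p-1}.
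\]
It is classical \cite{We} that $L_-\ge0$ with kernel spanned by $U$, and that $L_+$ is invertible with exactly one negative eigenvalue, which is simple. Put $Y=U/2+xU'$. Then
\[
L_+U=-(p-1)U^p,\qquad L_+Y=-2U-(\sigma-2)U^p,
\]
and $(U,Y)=0$, $(U^p,Y)>0$, where $(\cdot,\cdot)$ is the product of $L^2(\R^+)$. As $\sigma>2$, it follows that $(L_+y,y)<0$ for every $y$ on the segment joining $U$ to $Y$.

Suppose the lemma is false. Then, along a subsequence and after a change of phase, there are functions $\varphi_n+\epsilon_nw_n$ satisfying $I\le I(\varphi_n)$ and $N\le0$, with
\[
0<\epsilon_n\to0,\qquad\|w_n\|_{H^1}=1,\qquad\int\varphi_n^p\im w_n=0,
\]
and such that $\liminf\epsilon_n^{-1}\max\{N,Q_{a_n}\}\ge0$ along them. The orthogonality expresses the optimality of the phase. We may assume that $w_n$ converges on $e_n$, weakly in $H^1_{\rm loc}$ and locally uniformly, to some $w^1+iw^2\in H^1(\R^+)$.

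We expand $I$ to second order at its critical point $\varphi_n$. By \eqref{conv},
\[
\int_{\R^+}U^{p-1}\big(p(w^1)^2+(w^2)^2\big)\ge1\ge\|w^1+iw^2\|_{H^1}^2 .
\]
So the limit is not zero, and $(L_+w^1,w^1)+(L_-w^2,w^2)\le0$. Since $(U^p,w^2)=0$, we conclude that $w^1\ne0$ and $(L_+w^1,w^1)\le0$.

If $(L_+y,y)<0$, the form of $L_+$ is positive definite on $\{w:(L_+y,w)=0\}$. Hence $(L_+y,w^1)\ne0$ for every $y$ on the above segment. In particular $(L_+U,w^1)$ and $(L_+Y,w^1)$ are nonzero and have the same sign.

Finally, $a_n'$ is bounded and tends to $1$ locally, while $a_n''\to0$ uniformly. Expanding to first order and using \eqref{conv}, we find
\begin{align*}
\epsilon_n^{-1}N(\varphi_n+\epsilon_nw_n)&\to-(p-1)(U^p,w^1)=(L_+U,w^1),\\
\epsilon_n^{-1}Q_{a_n}(\varphi_n+\epsilon_nw_n)&\to2(U',(w^1)')-\sigma(U^p,w^1)=(L_+Y,w^1).
\end{align*}
The first limit is nonpositive. So both limits are negative, which is a contradiction.
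\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
If $u\ne0$ solves \eqref{stat} and $\theta>1$, then $I(\theta u)<I(u)$ and $N(\theta u)<0$. For a least action solution, \eqref{IN} gives $M(u)\le Cd\le C$. Thus $M(\theta u)\le c_*\ell$ for $\theta\le2$, as soon as the rescaled $\ell$ is large. Claim 1 then follows from Theorem \ref{thm:main}.

We turn to Claim 2. Fix $\varepsilon\le\varepsilon_1$ with $\max\{\varepsilon,C_1\sqrt\varepsilon\}<c_2r_0$. By \eqref{conv}, for $n$ large and every $\theta>1$ close enough to $1$, the datum $u_0=\theta\varphi_n$ satisfies the assumptions of Lemma \ref{lem:pass} on $\G_n$. Moreover $r_n(u_0)<r_0$ and $0<\nu(0)\le\varepsilon$.

Since $I(\psi(t))=I(u_0)<I(\varphi_n)$, the distance $r_n(\psi(t))$ is bounded from below by a positive constant. As long as it is at most $r_0$, the solution is bounded in $H^1$, and Lemma \ref{lem:cone} prevents $N(\psi(t))$ from reaching $0$. By the same lemma and \eqref{virial}, the bounded quantity $B_{a_n}(\psi(t))$ then decreases at a rate bounded away from zero. This cannot last forever. Hence there is a first time $t_*\in(0,T_+)$ with $r_n(\psi(t_*))=r_0$, and at that time $\nu(t_*)\ge c_2r_0$.

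The component of $\{\nu>\varepsilon\}$ containing $t_*$ has its left endpoint in $[0,t_*)$, and $\nu(t_*)>C_1\sqrt\varepsilon$. By Lemma \ref{lem:pass}, its right endpoint is finite and does not lie in $(T_-,T_+)$. Thus $T_+<\infty$. Since $u_0$ is real, $T_-=-T_+$.
\end{proof}

\end{document}
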